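\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}^2}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ep}{\varepsilon}
\newcommand{\na}{\nabla}
\newcommand{\si}{\sigma}
\newcommand{\lm}{\lambda}
\newcommand{\hj}{\hat\jmath}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\supp}{\operatorname{supp}}

\title{Global Convergence through Collisions and Annihilation of Defects for the Two-Dimensional Ginzburg--Landau Nematic Liquid Crystal Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

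\begin{document}
\maketitle

\begin{abstract}
We consider the Lin--Liu model of nematic liquid crystal flow on the two-dimensional torus. The director carries point defects of core size $\ep$, so the energy is of order $|\log\ep|$. For data bounded in weak $L^2$, with defects of any signs, degrees and mutual distances, we prove estimates that are uniform in $\ep$ and in time. Along a subsequence the solutions converge for all time, through every collision, to a distributional solution of the Ericksen--Leslie system with point defects. Apart from finitely many times, the energy is $\pi N|\log\ep|+O(1)$, where $N$ is the sum of the squared degrees. We also show that a close pair of opposite defects annihilates in a time bounded independently of $\ep$. Afterwards the limit flow is smooth and decays exponentially.
\end{abstract}

\section{Introduction and main results}

The Ginzburg--Landau model for the flow of a planar nematic liquid crystal is the system
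\begin{equation}\label{GL}
\begin{cases}
u_t+u\cdot\na u-\mu\Delta u+\na P=-\div(\na d\odot\na d),\\
\div u=0,\\
d_t+u\cdot\na d=\tau,\qquad \tau\triangleq\Delta d+\ep^{-2}(1-|d|^2)d .
\end{cases}
\end{equation}
Here $t\ge0$ and $x\in\T=\R^2/\mathbb Z^2$. The unknowns are the velocity $u$, the pressure $P$ and the director $d\in\R^2\cong\mathbb C$. The viscosity $\mu>0$ is fixed, and $\ep>0$ is the size of a defect core. We prescribe smooth periodic data
\begin{equation}\label{data}
(u,d)|_{t=0}=(u_0^\ep,d_0^\ep),\qquad \div u_0^\ep=0,\qquad |d_0^\ep|\le1 .
\end{equation}
For fixed $\ep$ there is a unique global smooth solution $(u^\ep,d^\ep)$; see Lin--Liu \cite{LL}. It satisfies $|d^\ep|\le1$ and
\begin{equation}\label{law}
E_\ep'(t)=-D_\ep(t),
\end{equation}
where
\[
E_\ep\triangleq\int\Big(\frac{|u^\ep|^2}2+e_\ep(d^\ep)\Big)dx,\quad
e_\ep(d)\triangleq\frac{|\na d|^2}2+\frac{(1-|d|^2)^2}{4\ep^2},\quad
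D_\ep\triangleq\int\big(\mu|\na u^\ep|^2+|\tau^\ep|^2\big)dx .
\]
As $\ep\to0$ one expects to recover Lin's simplification \cite{Lin89} of the equations of Ericksen \cite{Er} and Leslie \cite{Le}:
\begin{equation}\label{EL}
\begin{cases}
u_t+u\cdot\na u-\mu\Delta u+\na P=-\div(\na d\odot\na d),\qquad \div u=0,\\
d_t+u\cdot\na d=\Delta d+|\na d|^2d,\qquad |d|=1 .
\end{cases}
\end{equation}

The finite-energy theory in two dimensions is well developed. Global weak solutions of \eqref{EL} were constructed by Lin--Lin--Wang \cite{LLW} and Hong \cite{Hong}, and by Hong--Xin \cite{HX} for the Oseen--Frank energy. Feng--Hong--Mei \cite{FHM} justified the limit $\ep\to0$ during the lifespan of a strong solution. Kortum \cite{Kor} and Du--Huang--Wang \cite{DHW} justified it for all time when $E_\ep(0)$ is bounded. For planar directors, Lei--Wang \cite{LW1,LW2} recently obtained global strong solutions with large data for compressible and for nonhomogeneous fluids. They write $d=(\cos\theta,\sin\theta)$, which turns the tension field into $\Delta\theta$, and on the torus they subtract the winding part $\mathbf k\cdot x$ from $\theta$.

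These results do not cover point defects of a planar director, since a defect of degree $n$ costs the energy $\pi n^2|\log\ep|$. Without the fluid, the motion of such defects up to their first collision was determined by Lin \cite{Lin96} and Jerrard--Soner \cite{JS}. The continuation past collisions was achieved about ten years later by Bethuel--Orlandi--Smets \cite{BOS1,BOS2,BOS3} and Serfaty \cite{Se}. With the fluid, the closest work we know is that of Gan--Hu--Lin \cite{GHL}. They study a modified model with an averaged transport velocity, and show that the defects follow that velocity.

For \eqref{GL} itself, the annihilation of defects has been a standard numerical experiment since Liu--Walkington \cite{LWa}, and physicists have found that the induced flow strongly affects defect motion \cite{KLM,TDY}. To our knowledge it has remained open whether \eqref{GL} has any limit after a collision. An annihilation releases energy of order $|\log\ep|$, and \eqref{law} does not prevent it from becoming kinetic energy. We settle this question on the torus.

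We first fix notation. We write $\|\cdot\|_p$ for the norm of $L^p(\T)$, $L^{2,\infty}$ for weak $L^2$, and $|x-y|$ for the distance on $\T$. We set
\[
L\triangleq|\log\ep|,\quad x^\bot\triangleq(-x_2,x_1),\quad \na^\bot\triangleq(-\partial_2,\partial_1),\quad \curl v\triangleq\na^\bot\cdot v,\quad \Gamma(x)\triangleq x^\bot/|x|^2 .
\]
The matrix $\na d\odot\na d$ has entries $\partial_id\cdot\partial_kd$. The Green function $G$ solves $\Delta G=\delta_0-1$ on $\T$. The operator $\Q$ is the orthogonal projection onto curl-free vector fields, constants included. With $d\times\tilde d\triangleq d^1\tilde d^2-d^2\tilde d^1$, we put
\begin{equation}\label{jb}
j=j(d)\triangleq d\times\na d,\qquad b\triangleq\Q j(d).
\end{equation}
Where $d=e^{i\theta}$ one has $j=\na\theta$. Thus $b$ is what remains of $\na\theta$ when the vortex part is removed.

\begin{definition}\label{def}
A weak solution of \eqref{EL} with point defects and with data $(u_0,d_0)$ is a pair $(u,d)$ with $\div u=0$ and $|d|=1$ that has the following properties.

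(a) For each $T<\infty$ we have $u\in L^2(0,T;L^2)$, $u,b\in L^{3/2}(0,T;H^1)$ and $d\in L^3(0,T;W^{1,3/2})$.

(b) For a.e.\ $t$ there are finitely many distinct points $x_\alpha(t)$, the defects, and nonzero integers $n_\alpha(t)$, their degrees, such that
\begin{equation}\label{dec}
j(d)=2\pi\sum_\alpha n_\alpha\na^\bot G(\cdot-x_\alpha)+b .
\end{equation}

(c) The equation $d_t+u\cdot\na d=i\,d\,\div b$ holds in $\mathcal D'(\T\times(0,\infty))$, and $d(0)=d_0$.

(d) For every divergence-free $v\in C_c^\infty(\T\times[0,\infty))$,
\begin{equation}\label{weak}
\int u_0\cdot v(0)\,dx+\int_0^\infty\!\!\int\big(u\cdot v_t+(u\otimes u-\mu\na u):\na v\big)dxdt+\int_0^\infty S(t)[v(t)]\,dt=0,
\end{equation}
where
\[
S(t)[v]\triangleq\lim_{\rho\to0}\int_{\T\setminus\bigcup_\alpha B_\rho(x_\alpha(t))}\na d\odot\na d:\na v\,dx .
\]
\end{definition}

Away from the defects, $i\,d\,\div b=\Delta d+|\na d|^2d$. The limit defining $S$ exists. Indeed, $\na d\odot\na d=j\otimes j$, the field $j-n_\alpha\Gamma(\cdot-x_\alpha)$ is of class $H^1$ near $x_\alpha$, and an integration by parts along the circle gives
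\begin{equation}\label{circ}
\int_{\partial B_\rho(0)}\Gamma\otimes\Gamma:\na v\,ds=0\qquad\text{whenever }\div v=0 .
\end{equation}
The test fields in \eqref{weak} need not vanish at the defects or at collisions.

Throughout the paper we assume that, for some $M\ge1$ independent of $\ep$,
\begin{equation}\label{H}
E_\ep(0)\le M|\log\ep|,\qquad \|u_0^\ep\|_{L^{2,\infty}}+\|\na d_0^\ep\|_{L^{2,\infty}}\le M .
\end{equation}
The first theorem gives bounds on the whole time axis.

\begin{theorem}\label{th1}
Assume \eqref{data} and \eqref{H}. There are positive constants $C,c,\ep_0$, depending only on $M$ and $\mu$, such that for all $\ep<\ep_0$ and $\Lambda\ge C$,
\begin{gather}
\Big|\Big\{t>0:\ \|u^\ep\|_2^2+\|b^\ep\|_2^2+\dist\big(E_\ep,\,\pi|\log\ep|\,\mathbb Z\big)>\Lambda\Big\}\Big|\le Ce^{-c\Lambda},\label{t11}\\
\big|\{t>0:\ D_\ep(t)>\Lambda\}\big|\le C\Lambda^{-1}\log\Lambda .\label{t12}
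\end{gather}
\end{theorem}

The second theorem describes the limit for all time.

\begin{theorem}\label{th2}
Assume \eqref{data} and \eqref{H}. Every sequence $\ep\to0$ has a subsequence along which, for all $T<\infty$ and $\delta\in(0,1)$,
\begin{equation}\label{conv}
u^\ep\to u\ \text{ in }C([0,T];H^{-\delta})\cap L^2(0,T;L^2),\qquad d^\ep\to d\ \text{ in }C([0,T];H^{1-\delta}).
\end{equation}
The limit is a weak solution of \eqref{EL} with point defects. Moreover, there are times $0=T_0<T_1<\dots<T_k<T_{k+1}=\infty$ and even integers $M/\pi\ge N_0>\dots>N_k\ge0$ with the following properties.

1) (Degrees) For a.e.\ $t\in(T_i,T_{i+1})$ we have $\sum_\alpha n_\alpha(t)^2=N_i$.

2) (Energy) There is $C=C(M,\mu)$ such that, for every $t\in(T_i,T_{i+1})$ and all small $\ep$ in the subsequence,
\begin{equation}\label{t22}
-C\log\Big(2+\frac1{T_{i+1}-t}\Big)\le E_\ep(t)-\pi N_i|\log\ep|\le C\log\Big(2+\frac1{t-T_i}\Big).
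\end{equation}
In particular, $\int D_\ep\,dt$ stays bounded on compact subsets of $(T_i,T_{i+1})$.

3) (Regularity and decay) If $N_k=0$, then $(u,d)$ is smooth for $t>T_k$. There are constant vectors $m_0\in\R^2$ and $\mathbf k\in2\pi\mathbb Z^2$ such that $\|u-m_0\|_2+\|j(d)-\mathbf k\|_2$ decays exponentially as $t\to\infty$.
\end{theorem}

The third theorem shows that annihilation does occur.

\begin{theorem}\label{th3}
In addition to \eqref{data} and \eqref{H}, assume that $d_0^\ep\to d_0$ in $L^2$ and that
\begin{equation}\label{dip}
\curl j(d_0)=2\pi(\delta_{x_+}-\delta_{x_-}),\qquad |x_+-x_-|=l>0,\qquad E_\ep(0)\le2\pi\log(l/\ep)+M .
\end{equation}
There are positive constants $l_0,C,c$, depending only on $M$ and $\mu$, such that for $l\le l_0$ every limit in Theorem \ref{th2} satisfies
\[
k=1,\qquad N_0=2,\qquad N_1=0,\qquad 0<T_1\le Cl^{\,c}.
\]
The distance between the two defects tends to zero as $t\uparrow T_1$, and the solution is smooth for $t>T_1$.
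\end{theorem}

\begin{remark}
Condition \eqref{H} allows a bounded number of standard vortices of any fixed degrees at arbitrary, even $\ep$-dependent, positions. One may add a phase bounded in $H^1$ and a velocity bounded in $L^2$. The first bound in \eqref{H} is not sufficient by itself, as one sees by taking $d_0^\ep\equiv1$ and $u_0^\ep=\sqrt L\,(\sin2\pi x_2,0)$.
\end{remark}

\begin{remark}
Conditions \eqref{H} and \eqref{dip} hold for small $\ep$, with $M$ independent of $l$, for $u_0^\ep=0$ and
\[
d_0^\ep=f\Big(\frac{|x-x_+|}\ep\Big)f\Big(\frac{|x-x_-|}\ep\Big)\exp\Big(i\chi\operatorname{Arg}\frac{x-x_+}{x-x_-}\Big).
\]
Here $0\le f\le1$ vanishes near $0$ and equals $1$ on $[1,\infty)$, and $\chi$ is a cut-off between $B_{1/8}(x_+)$ and $B_{1/4}(x_+)$. Without the fluid, such a pair moves only on the time scale $|\log\ep|$ \cite{Lin96,JS}. The annihilation in Theorem \ref{th3} is therefore caused by the flow that the defects generate.
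\end{remark}

\begin{remark}
We do not claim that the limit is unique, and we do not treat domains with boundary. The exponent $c$ in Theorem \ref{th3} is not optimized; scaling suggests $c=2$. Collisions that preserve $\sum n_\alpha^2$ are not excluded between the times $T_i$, and the equations hold through them as well.
\end{remark}

Let us describe the proof. The analysis of the heat flow in \cite{BOS1,BOS2,BOS3} uses parabolic monotonicity formulas, for which we have no substitute in the presence of a fluid. We start instead from the observation of Lei--Wang \cite{LW1}: once the topological part of the angle is removed, the dissipation controls two derivatives of the rest \emph{linearly}. In our setting this reads
\begin{equation}\label{key}
\div b=d\times\tau,\qquad \|\na b\|_2\le\|\tau\|_2 .
\end{equation}
It holds for every $\ep$, whatever the vortices do. Related splittings into vortex and phase parts appear in \cite{BBH,BOS1}. Put $U=(u,b)$ and $Y=\|U\|_2^2$, and let $H$ be a truncated maximal function of $D_\ep$.

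The first step is to prove that
\[
\big|E_\ep-\pi NL-\tfrac12Y\big|\le\tfrac14Y+C\log H
\]
for some integer $N=N(t)$. The obstacle is a small cluster of vortices with $(\sum q_i)^2\ne\sum q_i^2$. Such clusters are called unbalanced in \cite{Se}, and they are also central in \cite{BOS2}. The static lower bound for their dissipation degenerates as $\ep\to0$. We show that they drive the fluid, which gives a lower bound independent of $\ep$.

The second step is to prove $Y\le C\log H$. We split $U$ into low and high frequencies, in the spirit of Schonbek \cite{Sch}. When the dissipation is moderate, \eqref{key} controls the high frequencies. The remaining times form a set so small that the low frequencies hardly change across it. Hence $Y$ cannot jump when $N$ does, and \eqref{law} controls $Y$ while $N$ is constant. The size of the exceptional set depends on the bound for $Y$ that is being proved. We close this loop by descending from the dissipation level $\ep^{-c}$ to a level of order one.

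Section 2 treats a single time slice. Section 3 contains the two steps above, and Section 4 proves the theorems.

\section{Preliminaries}

From now on $C$ and $c$ depend only on $M$ and $\mu$ unless a subscript says otherwise, and $\ep$ is small. Let $P_\lm$ be the Fourier projection onto frequencies of length at most $\lm$.

\begin{lemma}\label{l21}
For $\lm\ge2$ and $2\le p<\infty$,
\begin{gather*}
\|P_\lm f\|_2\le C\lm\|f\|_1,\qquad \|\na P_\lm f\|_\infty\le C\lm^2\|f\|_2,\qquad \|f-P_\lm f\|_2\le\lm^{-1}\|\na f\|_2,\\
\|P_\lm f\|_2\le C\sqrt{\log\lm}\,\|f\|_{L^{2,\infty}},\qquad \|f\|_p\le C\sqrt p\,\|f\|_{H^1}.
\end{gather*}
\end{lemma}

These are standard. For the fourth, normalize $\|f\|_{L^{2,\infty}}=1$, split $f$ at height $\lm$, and apply the first inequality to the large part.

For a smooth map $d$ put $\si\triangleq1-|d|^2$, and define $\tau$ as in \eqref{GL}. Then
\begin{gather}
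\div j=d\times\tau,\label{i1}\\
-\tfrac12\Delta\si+\ep^{-2}|d|^2\si=|\na d|^2+d\cdot\tau,\label{i2}\\
\div\big(\na d\odot\na d-e_\ep(d)I\big)=\tau\cdot\na d .\label{i3}
\end{gather}
Identity \eqref{i1} gives \eqref{key}. We fix $\si_0\in(0,1/10]$ with $\si_0\|\Q\|_{L^4\to L^4}\le1/2$.

\begin{lemma}\label{l22}
Let $B$ be a disc and let $\ep_m\to0$. Let $d_m$ be smooth maps with $0\le\si_m\le\si_0$ in $B$, and suppose that $\int_Be_{\ep_m}(d_m)dx+\|\tau_m\|_{L^2(B)}$ is bounded. Then $(d_m)$ is precompact in $H^1_{\rm loc}(B)$.
\end{lemma}

\begin{proof}
Write $d_m=|d_m|e^{i\theta_m}$, with the mean of $\theta_m$ in $[0,2\pi)$. Along a subsequence, $\theta_m\rightharpoonup\theta$ in $H^1(B)$ and $\si_m\to0$ a.e. Let $\chi\in C_c^\infty(B)$. By \eqref{i1}, $\div(|d_m|^2\na\theta_m)$ is bounded in $L^2$. Testing with $\chi^2(\theta_m-\theta)$ gives $\chi\na\theta_m\to\chi\na\theta$ in $L^2$.

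Next test \eqref{i2} with $\chi^2\si_m$, and use $|\na d_m|^2\le|\na\si_m|^2+|\na\theta_m|^2$. We get
\[
\Big(\frac12-\si_0\Big)\int\chi^2|\na\si_m|^2dx\le\int\chi^2\si_m|\na\theta_m|^2dx+o(1)\to0 .\qedhere
\]
\end{proof}

Fix a smooth function $\gamma:[0,1]\to[1,\infty)$ that is constant near $0$ and equals $1/\rho$ for $\rho\ge1/2$. Put $\Pi(z)\triangleq\gamma(|z|)z$. We call a smooth map $d:\T\to\mathbb C$ \emph{admissible} if
\[
|d|\le1,\qquad \int e_\ep(d)\,dx\le ML,\qquad \|\tau\|_2\le\ep^{-1/8}.
\]
For such a map we set
\[
\Sigma\triangleq\{\si\ge\si_0\},\qquad \hj\triangleq j(\Pi(d))=\gamma(|d|)^2j,\qquad \omega\triangleq\curl\hj,\qquad w\triangleq\na^\bot G*\omega .
\]
Since $|\Pi(d)|=1$ where $|d|\ge1/2$, the function $\omega$ is supported in $\Sigma$. The first step of the next proof is the bad-disc argument of \cite{BBH,Str}.

\begin{lemma}\label{l23}
Let $d$ be admissible. There is a set $\mathcal Z\subset\Sigma$ of at most $C$ points such that $\Sigma\subset\bigcup_{z\in\mathcal Z}B_{3\ep}(z)$. Moreover,
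\begin{gather}
\|\omega\|_1+\ep^{4/3}\|\omega\|_3\le C,\qquad |w(x)|\le C\sum_{z\in\mathcal Z}\frac1{\ep+|x-z|},\label{s1}\\
\ep^{-1}\|\si\|_2+\ep^{-1/2}\|j-w-b\|_{4/3}+\|\na d-id(w+b)\|_2\le C,\label{s2}\\
\|\na d\odot\na d-(w+b)\otimes(w+b)\|_1\le C .\label{s3}
\end{gather}
For every smooth divergence-free $v$,
\begin{equation}\label{s4}
\Big|\int\na d\odot\na d:\na v\,dx\Big|\le C\|\na v\|_\infty\Big(1+\int_{\supp v}\big(|w||b|+|b|^2\big)dx\Big).
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: the set $\Sigma$.} We have $|\Delta d|\le\ep^{-2}+|\tau|$. By interior elliptic estimates, $d(x_0+\ep\,\cdot)$ is bounded in $H^2(B_3)$, uniformly in $x_0$. Hence
\begin{equation}\label{core}
\|\na d\|_{L^p(B_{3\ep}(x_0))}\le C_p\,\ep^{2/p-1}\qquad(p<\infty).
\end{equation}
By H\"older continuity, $\ep^{-2}\int_{B_\ep(x_0)}\si^2dx\ge c$ if $x_0\in\Sigma$. Multiplying \eqref{i3} by $x-x_0$ gives
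\begin{equation}\label{poh}
\int_{B_\rho(x_0)}\frac{\si^2}{2\ep^2}dx\le\rho\int_{\partial B_\rho(x_0)}e_\ep\,ds+\rho\|\tau\|_2\|\na d\|_2 .
\end{equation}
For $\rho\le\ep^{1/4}$ the last term is at most $C\ep^{1/8}\sqrt L$. Therefore
\begin{equation}\label{low}
\rho\int_{\partial B_\rho(x_0)}e_\ep\,ds\ge c\qquad(x_0\in\Sigma,\ \ep\le\rho\le\ep^{1/4}).
\end{equation}
So each disc of radius $\ep^{1/2}$ centred in $\Sigma$ carries energy at least $cL$. It follows that $\Sigma$ is covered by at most $C$ discs of radius $2\ep^{1/2}$.

Around each of their centres choose $\rho\in(3\ep^{1/2},\ep^{1/4})$ with $\rho\int_{\partial B_\rho}e_\ep\,ds\le C$. By \eqref{poh}, the integral of $\ep^{-2}\si^2$ over the $\ep$-neighbourhood of $\Sigma$ is at most $C$. Hence a maximal $2\ep$-separated subset $\mathcal Z$ of $\Sigma$ has at most $C$ points.

Now \eqref{s1} follows from $|\omega|\le C|\na d|^2\mathbf 1_\Sigma$, from \eqref{core}, and from $|\na G(x)|\le C/|x|$.

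\emph{Step 2: phase and modulus.} The Hodge decomposition of $\hj$ is
\[
\hj=w+b+f,\qquad f\triangleq\Q(\hj-j).
\]
Outside $\Sigma$ we have $\hj-j=\si\hj$. By \eqref{s1}, \eqref{key} and \eqref{core}, each of $\|w\|_4$, $\|b\|_4$ and $\|\na d\|_{L^4(\Sigma)}$ is at most $C\ep^{-1/2}$. The choice of $\si_0$ then gives $\|\hj\|_4\le C\ep^{-1/2}+\frac12\|\hj\|_4$. Thus $\|\hj\|_4\le C\ep^{-1/2}$.

Multiply \eqref{i2} by $\si$ and integrate. Outside $\Sigma$ we have $|\na d|^2\le|\na\si|^2+|\hj|^2$, and the contribution of $\Sigma$ is bounded. Therefore
\[
\|\na\si\|_2^2+\ep^{-2}\|\si\|_2^2\le C+C\|\si\|_2\big(\|\hj\|_4^2+\|\tau\|_2\big)\le C+C\ep^{-1}\|\si\|_2 .
\]
Hence $\|\na\si\|_2+\ep^{-1}\|\si\|_2\le C$ and $\int\si|\hj|^2dx\le C$. Since $|\hj-j|\le C\si|\hj|$ everywhere, we obtain
\[
\|f\|_2\le C,\qquad \|\hj-j\|_{4/3}+\|f\|_{4/3}\le C\|\si\|_2\|\hj\|_4\le C\ep^{1/2}.
\]
Outside $\Sigma$,
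\[
\na d=id\,\hj+\frac d{|d|}\na|d|,\qquad \na d\odot\na d=(1-\si)\,\hj\otimes\hj+\na|d|\otimes\na|d| .
\]
Together with \eqref{core} and $\|\hj\|_4\|f\|_{4/3}\le C$, this proves \eqref{s2} and \eqref{s3}.

\emph{Step 3: the stress.} We use the symmetrization of Delort \cite{De} and Schochet \cite{Scho}:
\[
\int w\otimes w:\na v\,dx=-\int\omega\,w^\bot\cdot v\,dx=\frac12\iint\na G(x-y)\cdot\big(v(x)-v(y)\big)\omega(x)\omega(y)\,dxdy .
\]
The right side is at most $C\|\na v\|_\infty\|\omega\|_1^2$ in modulus. With \eqref{s3}, this gives \eqref{s4}.
\end{proof}

We next group the bad discs into well separated cores.

\begin{lemma}\label{l24}
There are $\kappa_0,q_*\ge1$, depending only on $M$, with the following property. Let $\kappa\ge\kappa_0$, let $\ep$ be small in terms of $\kappa$, and let $d$ be admissible. Then there are $r\in[\ep,C_\kappa\ep]$ and points $a_i\in\Sigma$ such that
\[
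\Sigma\subset\bigcup_iB_r(a_i),\qquad |a_i-a_l|\ge\kappa r\quad(i\ne l).
\]
The degrees $q_i\triangleq\frac1{2\pi}\int_{B_r(a_i)}\omega\,dx$ are nonzero integers with $\sum|q_i|\le q_*$, and
\begin{equation}\label{exp}
\Big|\int e_\ep(d)\,dx-\pi L\sum_iq_i^2-W-\frac12\|b\|_2^2\Big|\le C_\kappa,\qquad W\triangleq-\pi\sum_{i\ne l}q_iq_l\log|a_i-a_l| .
\end{equation}
\end{lemma}

\begin{proof}
Start with the centres $\mathcal Z$ and $r=3\ep$. Whenever two centres are closer than $\kappa r$, discard one and multiply $r$ by $\kappa+1$. This stops after at most $C$ steps. The number $q_i$ is the degree of $d$ on $\partial B_r(a_i)$, and $2\pi\sum|q_i|\le\|\omega\|_1$.

Suppose that $q_i=0$. On the annulus $2r<|x-a_i|<\kappa r/2$ we then have
\[
|w|\le\frac{Cr}{|x-a_i|^2}+\frac C{\kappa r}.
\]
Also $\|b\|_{L^2(B_{\kappa r}(a_i))}\le C(\kappa r)^{1/2}\ep^{-1/8}\le1$. By \eqref{s2}, the energy of the annulus is bounded independently of $\kappa$. By \eqref{low} it is at least $c\log(\kappa/4)$. This is impossible if $\kappa_0$ is large.

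Since $w$ and $b$ are orthogonal, \eqref{s2} and \eqref{s3} give $\int e_\ep\,dx=\frac12\|w\|_2^2+\frac12\|b\|_2^2+O(1)$. Furthermore,
\[
\frac12\|w\|_2^2=-\frac1{4\pi}\iint\log|x-y|\,\omega(x)\omega(y)\,dxdy+O(1).
\]
On $B_r(a_i)\times B_r(a_l)$ replace $|x-y|$ by $|a_i-a_l|$ if $i\ne l$, and by $\ep$ if $i=l$. By \eqref{s1} the error is at most $C_\kappa$. This yields \eqref{exp}.
\end{proof}

Put $\beta\triangleq10q_*^2$. A nonempty set $A$ of the points $a_i$ is a \emph{cluster} if its distance from the remaining points is at least $\beta\diam A$. Singletons and the full set are clusters.

Two clusters are nested or disjoint, since otherwise each diameter would be at least $\beta$ times the other. So a cluster $A$ with at least two points is partitioned by its maximal proper subclusters, which we call its \emph{children}. We set
\[
q(A)\triangleq\sum_{a_i\in A}q_i,\qquad I(A)\triangleq q(A)^2-\sum_{A'\text{ child of }A}q(A')^2 ,
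\]
and we call $A$ \emph{unbalanced} if $I(A)\ne0$. Let $s$ be the least diameter of an unbalanced cluster, with $s=1$ if there is none.

\begin{lemma}\label{l25}
The following hold, with constants independent of $\kappa$.

(i) Points in different children of $A$ are at distance at least $c\diam A$.

(ii) $|W|\le C\log(2/s)$.

(iii) If $A$ is a cluster with $\diam A<s$, then $q(A)^2=\sum_{a_i\in A}q_i^2>0$.
\end{lemma}

\begin{proof}
Let $a,a'$ lie in different children of $A$, and put $\rho=|a-a'|$. There are at most $q_*$ points. So for some integer $0\le p\le q_*$ the annulus $(4\beta)^p\rho<|x-a|\le(4\beta)^{p+1}\rho$ contains none of them. The points it encloses form a cluster containing $a$ and $a'$, and hence containing $A$. This proves (i).

Group the pairs in $W$ by the smallest cluster containing them. By (i),
\[
W=-\pi\sum_AI(A)\log\diam A+O(1),
\]
which gives (ii). Assertion (iii) follows by induction over subclusters, since every $q_i$ is nonzero.
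\end{proof}

\section{A priori estimates on $\T$}

In this section $(u,d)$ solves \eqref{GL}--\eqref{data} and satisfies \eqref{H}. We drop the index $\ep$ and define
\begin{gather*}
U\triangleq(u,b),\qquad Y\triangleq\|U\|_2^2,\qquad \xi\triangleq\int b\,dx,\qquad g\triangleq\dist(E,\pi L\mathbb Z),\\
H(t)\triangleq\max\Big\{2,\ \sup_{h>0}\frac1h\min\Big(1,\int_t^{t+h}D\,dt'\Big)\Big\},\qquad Z\triangleq Y+\log H .
\end{gather*}
The mean of $u$ is conserved. By \eqref{law}, \eqref{H} and \eqref{key},
\begin{equation}\label{basic}
Y\le2E\le2ML,\qquad \|\na U\|_2^2\le CD,\qquad \|u\|_{H^1}^2+\|b-\xi\|_{H^1}^2\le C(1+D),\qquad D\le H .
\end{equation}
If $H(t)>X\ge2$, then the mean of $D$ over $(t,t+h)$ exceeds $X$ for some $h<1/X$. The Hardy--Littlewood inequality therefore gives, for every interval $J$,
\begin{equation}\label{HL}
|\{t\in J:H(t)>X\}|\le\frac CX\Big(1+\int_JD\,dt\Big).
\end{equation}

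We call $t$ \emph{regular} if $D(t)\le\ep^{-1/4}$. At a regular time $d(t)$ is admissible. We then make any choice of cores in Lemma \ref{l24}, and obtain a number $s(t)$. At all other times,
\begin{equation}\label{irr}
E(t)\le ML\le4M\log H(t).
\end{equation}

\subsection{A priori estimates (I): quantization of the energy}

We start by bounding the nonlinear terms without any factor $L$.

\begin{lemma}\label{l31}
For all $t\ge0$, all smooth divergence-free $v$, and $1\le p<2$,
\[
\Big|\int\na d\odot\na d:\na v\,dx\Big|\le CZ\|\na v\|_\infty,\qquad \int|u||\na d|\,dx\le CZ,\qquad \|\na d\|_p^2\le C_pZ .
\]
\end{lemma}

\begin{proof}
If $t$ is not regular, use \eqref{irr}. Otherwise let $\mathcal N$ be the $1/H$-neighbourhood of $\mathcal Z$. By \eqref{s1},
\[
\|w\|_{L^2(\T\setminus\mathcal N)}^2\le C\log H,\qquad \|w\|_{L^{4/3}(\mathcal N)}\le CH^{-1/2},\qquad \|w\|_p\le C_p .
\]
Since $\|U\|_4^2\le C(Y+H)$, we get $\int|w||U|\,dx\le CZ$. Now apply \eqref{s2} and \eqref{s4}.
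\end{proof}

The next lemma says that a small unbalanced cluster forces a large dissipation, unless $\xi$ is large.

\begin{lemma}\label{l32}
There are $\kappa\ge\kappa_0$ and $\ep_0>0$, depending only on $M$ and $\mu$, such that for $\ep<\ep_0$ no regular time satisfies both
\begin{equation}\label{bad}
s(t)\le\kappa^{-1}H(t)^{-4}\qquad\text{and}\qquad s(t)|\xi(t)|\le\frac1{10q_*}.
\end{equation}
\end{lemma}

\begin{proof}
Suppose not. For each large integer $\kappa=m$ we then find a solution for which the set $\mathcal B_m$ of regular times satisfying \eqref{bad} is nonempty. Its parameter $\ep_m$ can be taken as small as we please. We arrange that $\ep_m\to0$ and that all core radii are at most $\ep_m^{3/4}$.

Since $s\ge\ep_m$, we can choose $t_m\in\mathcal B_m$ such that
\begin{equation}\label{min}
s_m\triangleq s(t_m)\le2\inf_{\mathcal B_m}s .
\end{equation}
Put $H_m=H(t_m)$, so that $s_mH_m\to0$. Let $A$ be an unbalanced cluster of diameter $s_m$ at time $t_m$, and let $x_m\in A$.

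\emph{Step 1: rescaling.} Write $x=x_m+s_my$ and $t=t_m+s_m^2\vartheta$, with $0\le\vartheta\le1$. Let $\tilde d$ be $d$ in these variables, and put
\[
(\tilde u,\tilde b,\tilde w,\tilde\xi)=s_m(u,b,w,\xi),\qquad (\tilde\tau,\tilde\omega)=s_m^2(\tau,\omega).
\]
Then $(\tilde u,\tilde d)$ solves \eqref{GL} with parameter $\ep_m/s_m\le1/m$. For a fixed disc $B$, H\"older's inequality and \eqref{basic} give
\begin{equation}\label{resc}
\|\tilde u\|_{H^1(B)}^2+\|\tilde b-\tilde\xi\|_{H^1(B)}^2+\|\tilde\tau\|_{L^2(B)}^2\le C_B\,s_m(1+D(t)).
\end{equation}
Since $2s_m^2H_m<1$, the definition of $H$ shows that
\begin{equation}\label{avg}
\int_{t_m}^{t_m+2s_m^2}D\,dt\le2s_m^2H_m .
\end{equation}
So the right side of \eqref{resc} tends to zero both at $\vartheta=0$ and in $L^1(0,1)$.

Pass to a subsequence along which the degrees and the cluster structure at time $t_m$ do not depend on $m$. We may assume that the rescaled centres converge to points $y_i\in\R^2\cup\{\infty\}$, and that $\tilde\xi(0)\to\xi_*$. By \eqref{s1} and \eqref{s2}, $\tilde d(0)$ is bounded in $W^{1,3/2}_{\rm loc}$. So we may also assume that it converges in $L^3_{\rm loc}$ to a map $d_*$. The same estimates give $|d_*|=1$ and
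\[
j_*\triangleq j(d_*)=\xi_*+\sum_{y_i\ne\infty}q_i\Gamma(\cdot-y_i).
\]

\emph{Step 2: the force.} Select one point in each child of $A$. By Lemma \ref{l25}(i) and the definition of a cluster, the limit sets of the children and of the complement of $A$ are pairwise disjoint. Cutting off affine stream functions, we find a divergence-free $v\in C_c^\infty(\R^2)$ that is constant near each finite $y_i$, with the following values:
\begin{itemize}
\item if $a_i\in A$, the value is the limit of the point selected in the child containing $a_i$;
\item if $a_i\notin A$, the value is $0$.
\end{itemize}
In particular $|v(y_i)|\le1$.

The tensor $j_*\otimes j_*-\frac12|j_*|^2I$ is divergence free away from the $y_i$. Integrating by parts outside small discs around these points gives
\[
S_*\triangleq\int j_*\otimes j_*:\na v\,dy=\pi\sum_{y_i\ne y_l}q_iq_l\frac{(v(y_i)-v(y_l))\cdot(y_i-y_l)}{|y_i-y_l|^2}-2\pi\sum_iq_i\,\xi_*^\bot\cdot v(y_i),
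\]
where only finite points are counted. The quotient is within $2/\beta$ of $1$ for pairs in different children of $A$. It is within $1/\beta$ of $0$ for all other pairs. Hence
\begin{equation}\label{force}
|S_*|\ge\pi|I(A)|-\frac{2\pi q_*^2}\beta-2\pi q_*|\xi_*|\ge\frac{3\pi}5 .
\end{equation}

Put $S_m(\vartheta)\triangleq\int\na\tilde d\odot\na\tilde d:\na v\,dy$. At $\vartheta=0$ the rescaled cores have radius at most $1/m$, so they stay away from $\supp\na v$. The energy near this set is bounded, by \eqref{s1}, \eqref{s2} and \eqref{resc}. Lemma \ref{l22} therefore gives $S_m(0)\to S_*$.

On the other hand, \eqref{i3} gives $|S_m(0)|\le C_vs_m\ep_m^{-1/8}|\log\ep_m|^{1/2}$. In view of \eqref{force}, we must have $s_m>\ep_m^{1/2}$ for large $m$. Consequently $H_m\le\ep_m^{-1/8}$, and the core radii at all regular times are $o(s_m)$.

\emph{Step 3: bounds at later times.} In the rest of the proof, constants may depend on $v$ and $d_*$. We have $\partial_\vartheta\tilde d=\tilde\tau-\div(\tilde u\,\tilde d)$ and $|\tilde d|\le1$. So \eqref{resc} implies
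\begin{equation}\label{frozen}
\tilde d(\vartheta)\to d_*\quad\text{in }H^{-1}_{\rm loc},\ \text{ uniformly for }\vartheta\in[0,1].
\end{equation}
Choose $\zeta\in C_c^\infty(\R^2)$ with $\int\zeta d_*\,dy\ne0$. At a regular time, integrate $\na\tilde d-i\tilde d(\tilde w+\tilde b)$ against $\zeta$. By \eqref{s1}, \eqref{s2}, \eqref{resc} and \eqref{frozen}, this gives the first of the bounds
\begin{equation}\label{Sb}
|\tilde\xi|^2\le C(1+s_mD),\qquad |S_m(\vartheta)|\le C(1+s_mD).
\end{equation}
The second then follows from \eqref{s4}.

By \eqref{avg}, the values of $\vartheta$ that are not regular have measure at most $2\ep_m^{1/8}$. There $|S_m|\le C|\log\ep_m|$, so their contribution to $\int_0^1|S_m|d\vartheta$ tends to zero.

\emph{Step 4: no cores appear elsewhere.} Fix $\Lambda>2$. Let $t_m'=t_m+s_m^2\vartheta_m$ be any regular times with $\vartheta_m\in[0,1]$ and $H(t_m')\le\Lambda H_m$. We claim that $S_m(\vartheta_m)\to S_*$.

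By \eqref{Sb}, $\tilde\xi(\vartheta_m)$ is bounded, so $\tilde d(\vartheta_m)$ is bounded in $W^{1,3/2}_{\rm loc}$. By \eqref{frozen} it converges to $d_*$ in $L^3_{\rm loc}$. Hence $j(\tilde d(\vartheta_m))\to j_*$ in distributions. By \eqref{s2}, also $\tilde\omega(\vartheta_m)\to\curl j_*$.

Pass to a subsequence along which all rescaled centres at time $t_m'$ converge in $\R^2\cup\{\infty\}$. Suppose that some of them tend to a finite point different from every $y_i$. For large $m$, those tending to this point form a cluster of diameter $o(s_m)$. Its total degree is zero, because $\curl j_*$ has no atom there. Lemma \ref{l25}(iii) gives $s(t_m')=o(s_m)$. Since $H(t_m')\le\Lambda H_m$ and $s_m|\xi(t_m')|$ is bounded, $t_m'\in\mathcal B_m$ for large $m$. This contradicts \eqref{min}.

So the cores stay away from $\supp\na v$, and Lemma \ref{l22} proves the claim.

\emph{Step 5: conclusion.} Let $t\in[t_m,t_m+s_m^2]$. The terms with $h\ge s_m^2$ in the definition of $H(t)$ are at most $2H_m$. For the other terms we use \eqref{avg} and the Hardy--Littlewood inequality. It follows that the set of $\vartheta$ with $H>\Lambda H_m$ has measure at most $C/\Lambda$. Steps 3 and 4 now give
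\[
\limsup_{m\to\infty}\int_0^1|S_m-S_*|\,d\vartheta\le C/\Lambda .
\]
Since $\Lambda$ is arbitrary, $S_m\to S_*$ in $L^1(0,1)$.

Take $\chi\in C_c^\infty(0,1)$ with integral $1$, and test the rescaled momentum equation with $\chi(\vartheta)v(y)$. By \eqref{resc},
\[
\int_0^1\chi S_m\,d\v\vartheta=-\int_0^1\!\!\int\big(\chi'\,\tilde u\cdot v+\chi\,(\tilde u\otimes\tilde u-\mu\na\tilde u):\na v\big)dyd\vartheta\to0 .
\]
Thus $S_*=0$, which contradicts \eqref{force}.
\end{proof}

From now on $\kappa$ is fixed as in Lemma \ref{l32}. We put $N(t)\triangleq\sum q_i^2$ at regular times, and $N(t)\triangleq0$ otherwise.

\begin{lemma}\label{l33}
There is $C_0=C_0(M,\mu)$ such that, for all $t\ge0$,
\begin{equation}\label{quant}
\tfrac14Y-C_0\log H\le E-\pi NL\le Y+C_0\log H .
\end{equation}
\end{lemma}

\begin{proof}
If $t$ is not regular, use \eqref{basic} and \eqref{irr}. If $t$ is regular, Lemmas \ref{l25}(ii) and \ref{l32} give
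\[
|W|\le C\log H+C\log(2+|\xi|)\le C\log H+\tfrac14Y .
\]
Now \eqref{quant} follows from \eqref{exp}.
\end{proof}

Since $E$ is monotone, a bound for $g$ limits the time spent at high dissipation.

\begin{lemma}\label{l34}
Let $K\ge1$ and $X\ge2$, and suppose that $g\le K\log\max(X,H)$ on $[0,\infty)$. Then, for all $X'\ge X$,
\begin{equation}\label{distr}
|\{g>K\log X'\}|\le\frac{CK}{X'},\qquad \int_{\{H\le X'\}}D\,dt\le CK\log X',\qquad |\{H>X'\}|\le\frac{CK\log X'}{X'} .
\end{equation}
\end{lemma}

\begin{proof}
The function $E$ is continuous and nonincreasing, with values in $[0,ML]$. So for each integer $p\ge0$ the set
\[
\{K\log(2^pX')<g\le K\log(2^{p+1}X')\}
\]
is a union of at most $C$ intervals, and $\int D\,dt\le CK$ on each of them. On this set $H>2^pX'$. By \eqref{HL} its measure is at most $CK2^{-p}/X'$. Summing over $p$ gives the first bound.

Likewise, $\{g\le K\log X'\}$ is a union of at most $C$ intervals, on each of which $\int D\,dt\le2K\log X'$. This set contains $\{H\le X'\}$, which proves the second bound. Applying \eqref{HL} on these intervals and adding the first bound proves the third.
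\end{proof}

\subsection{A priori estimates (II): uniform bounds through collisions}

We now estimate how fast the low frequencies of $U$ can change. For $b$ we use the angle of a mollified director, whose vortices have a core size of our choice.

\begin{lemma}\label{l35}
There is $c_*=c_*(M,\mu)>0$ with the following property. Let $\lm\ge2$ and $\ep\le\ell\le e^{-2}$. Put $\Theta(t)=1$ if $t$ is regular and $\ell\,(Y+H)\le c_*$, and put $\Theta(t)=1+Z(t)$ otherwise. Then, for $0\le t_1\le t_2$,
\begin{equation}\label{lf}
\begin{aligned}
\|P_\lm(U(t_2)-U(t_1))\|_2\le{}&C\int_{t_1}^{t_2}\Big(\lm^2Z+\lm|\log\ell|^{1/2}\,\Theta\,(1+\sqrt D)\Big)dt\\
&+C\lm\ell^{1/2}\big(1+\|\na d(t_1)\|_{3/2}+\|\na d(t_2)\|_{3/2}\big)^2 .
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Test the momentum equation with divergence-free fields $v=P_\lm v$. Lemmas \ref{l21} and \ref{l31} give
\[
\|P_\lm u_t\|_2\le C\lm^2Z+C\lm\sqrt D .
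\]
Since $\Q$ commutes with $P_\lm$, it remains to treat $j(d)$.

Let $\eta_\ell$ be a standard mollifier supported in $B_\ell$. Put $d_\ell=\eta_\ell*d$ and $\hat d=\Pi(d_\ell)$. We have $|d-\Pi(d)|\le C\si$ and $\|\si\|_2\le C\ep\sqrt L$. Hence, at every time,
\[
\|d-\hat d\|_3\le C\|d-d_\ell\|_{3/2}^{1/2}+C\|\si\|_2^{2/3}\le C\ell^{1/2}(1+\|\na d\|_{3/2}).
\]
Moreover,
\[
j(d)-j(\hat d)=(d-\hat d)\times\na(d+\hat d)-\na(d\times\hat d).
\]
So at $t_1$ and $t_2$ the norm $\|P_\lm(j(d)-j(\hat d))\|_2$ is bounded by the last term of \eqref{lf}.

Next we use
\begin{equation}\label{jt}
\partial_tj(\hat d)=\na(\hat d\times\hat d_t)+2\,\hat d_t\times\na\hat d .
\end{equation}
Since $|\hat d_t|\le C\eta_\ell*|\tau|+C\eta_\ell*(|u||\na d|)$, Lemmas \ref{l21} and \ref{l31} give
\begin{equation}\label{jt1}
\|P_\lm\na(\hat d\times\hat d_t)\|_2\le C\lm\sqrt D+C\lm^2Z .
\end{equation}
The second term of \eqref{jt} vanishes outside $O(t)\triangleq\{|d_\ell|\le1/2\}$. We claim that
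\begin{equation}\label{area}
|O(t)|\le C\Theta(t)\ell^2 .
\end{equation}

If $t$ is not regular, then $|O|\le C\|d-d_\ell\|_2^2+C\|\si\|_2^2\le C\ell^2L$, and \eqref{irr} gives the claim.

Let $t$ be regular, and put $R=\na d-id(w+b)$. Let $x\in O$ be at distance at least $C'\ell$ from $\mathcal Z$, where $C'$ is a large constant. Then $|d|\ge9/10$ on $B_\ell(x)$, so Poincar\'e's inequality gives $\|\na d\|_{L^2(B_\ell(x))}\ge c$. By \eqref{s1}, $\|w\|_{L^2(B_\ell(x))}\le C/C'$. Fixing $C'$ large, we obtain
\[
\int_{B_\ell(x)}\big(|b|^2+|R|^2\big)\ge c .
\]
By Chebyshev's inequality and \eqref{s2}, such points $x$ fill a set of measure at most $C\ell^2(1+Y)$. If $\ell(Y+H)\le c_*$, then $\int_{B_\ell(x)}|b|^2\le C\ell\|b\|_4^2\le Cc_*$. For small $c_*$ the term $|b|^2$ can then be dropped, and the measure is at most $C\ell^2$. This proves \eqref{area}.

Finally, $|\na\hat d|\le C/\ell$. Writing $u\cdot\na d=\div(u\,d)$, we also have $|\hat d_t|\le C\eta_\ell*|\tau|+C|\na\eta_\ell|*|u|$. With $p=|\log\ell|$, Lemma \ref{l21}, \eqref{basic} and \eqref{area} yield
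\[
\|\hat d_t\times\na\hat d\|_1\le C\ell^{-1}|O|^{1/2}\|\tau\|_2+C\ell^{-2}|O|^{1-1/p}\|u\|_p\le C|\log\ell|^{1/2}\,\Theta\,(1+\sqrt D).
\]
Apply $P_\lm$ to \eqref{jt} and integrate in time. The last bound and \eqref{jt1} give \eqref{lf}.
\end{proof}

We can now prove the main estimate.

\begin{lemma}\label{l36}
There is $K_0=K_0(M,\mu)\ge1$ such that
\begin{equation}\label{main}
Y(t)+g(t)\le K_0\log H(t)\qquad\text{for all }t\ge0 .
\end{equation}
Consequently \eqref{distr} holds with $K=K_0$ for all $X'\ge2$.
\end{lemma}

\begin{proof}
A constant $C_1\ge10$, depending only on $M$ and $\mu$, will be specified in Step 3. Put
\[
c_1=\frac1{4C_1},\qquad K=\frac{2M}{c_1}\ge C_1 .
\]
For $X\ge2$ consider the statement
\[
\mathcal P(X):\qquad Y(t)\le K\log\max(X,H(t))\quad\text{for all }t\ge0 .
\]
By \eqref{basic}, $\mathcal P(\ep^{-c_1})$ holds. We shall find $X_0$, independent of $\ep$, such that
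\begin{equation}\label{step}
\mathcal P(X^2)\ \Longrightarrow\ \mathcal P(X)\qquad\text{whenever }X_0\le X\le\ep^{-c_1}.
\end{equation}
Iterating, we obtain $\mathcal P(X)$ for some $X\le X_0^2$. Together with \eqref{quant}, this gives \eqref{main}.

So assume $\mathcal P(X^2)$, and put $\Lambda=\log X$. It suffices to prove that
\begin{equation}\label{goal}
Y\le C_1\Lambda\quad\text{on }\{H\le X^2\}.
\end{equation}
Below, constants written $C_K$ may depend on $K$, whereas $C$ and $C_2$ do not.

\emph{Step 1: choice of a dissipation level.} By $\mathcal P(X^2)$ and \eqref{quant},
\begin{equation}\label{Zb}
Z+g\le C_K\log\max(X,H).
\end{equation}
Lemma \ref{l34} and a dyadic summation give
\begin{equation}\label{tail}
\int_{\{H\le X^8\}}D\,dt\le C_K\Lambda,\qquad \int_{\{H>X^8\}}\sqrt H\,\log H\,dt\le C_KX^{-3}.
\end{equation}
By Fubini's theorem,
\[
\int_{X^2}^{X^3}\Big(\sqrt{X'}\int_{\{D>X',\ H\le X^8\}}\sqrt D\,dt\Big)\frac{dX'}{X'}\le2\int_{\{H\le X^8\}}D\,dt\le C_K\Lambda .
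\]
The interval $[X^2,X^3]$ has logarithmic length $\Lambda$. So for some $X'=X_1$ in it, the expression in parentheses is at most $C_K$. Define
\[
F\triangleq\{t\ge0:\ D(t)\le X_1,\ H(t)\le X^8\},\qquad F^c\triangleq[0,\infty)\setminus F .
\]
Then $F\supset\{H\le X^2\}$. By the choice of $X_1$ and by \eqref{tail},
\begin{equation}\label{Fc}
\int_{F^c}\sqrt D\,dt\le C_KX_1^{-1/2},\qquad h\triangleq3|F^c|+X_1^{-1}\le C_KX_1^{-1}.
\end{equation}

\emph{Step 2: $Y$ does not jump on $F$.} Let $t\in F\cup\{0\}$ and $t'\in F$, with $0\le t'-t\le h$. We apply Lemma \ref{l35} with
\[
\lm^2=X_1/\Lambda,\qquad \ell=X^{-10}.
\]
Since $c_1\le1/40$, we have $\ell\ge\ep$, and all times with $H\le X^8$ are regular. If $X_0$ is large, then $\Theta=1$ at these times, by \eqref{Zb}. From \eqref{Zb}--\eqref{Fc} we obtain
\begin{align*}
\lm^2\int_t^{t'}Z&\le C_K\frac{X_1}\Lambda\big(\Lambda h+X^{-3}\big)\le C_K,\\
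\lm|\log\ell|^{1/2}\int_t^{t'}\Theta\,(1+\sqrt D)&\le C_KX_1^{1/2}\big(hX_1^{1/2}+X_1^{-1/2}+X^{-3}\big)\le C_K .
\end{align*}
The last term of \eqref{lf} is at most $C_KX^{3/2}X^{-5}\Lambda$. Here we use Lemma \ref{l31} on $F$, and \eqref{H} at time $0$. Therefore
\[
\|P_\lm(U(t')-U(t))\|_2\le C_K .
\]
For the high frequencies we use \eqref{key}:
\[
\|U(t')-P_\lm U(t')\|_2^2\le C\lm^{-2}D(t')\le C\Lambda .
\]
Also $\|P_\lm U(0)\|_2^2\le C\Lambda$, by \eqref{H} and Lemma \ref{l21}.

Take $X_0$ so large that $C_K^2\le\Lambda$. We conclude that there is $C_2\ge1+8C_0$, \emph{independent of $K$}, such that
\begin{equation}\label{jump}
Y(t')\le C_2\Lambda\quad\text{if }t=0,\qquad\qquad Y(t')\le2Y(t)+C_2\Lambda\quad\text{if }t\in F .
\end{equation}

\emph{Step 3: conclusion.} Let $t<t'$ lie in $F$, and suppose that $N(t)=N(t')$. Since $E(t')\le E(t)$, \eqref{quant} gives
\begin{equation}\label{run}
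Y(t')\le4Y(t)+8C_2\Lambda .
\end{equation}
We now set $C_1=25^{M+1}C_2$.

Let $t\in F$. Every interval longer than $|F^c|$ meets $F$. So there are points $t_1<\dots<t_n=t$ of $F$ with $t_1\le h$ and $t_{i+1}-t_i\le h$. Suppose that $Y(t_p)>C_1\Lambda$ for some $p$, and take the least such $p$.

By \eqref{jump}, $Y(t_i)\le3C_1\Lambda$ for $i\le p$. Then \eqref{quant} gives
\[
|E(t_i)-\pi N(t_i)L|\le4C_1\Lambda\le L\qquad(i\le p).
\]
So $N(t_i)$ is the integer nearest to $E(t_i)/(\pi L)$. It is therefore nonincreasing in $i$, and it lies in $[0,M]$. Thus $t_1,\dots,t_p$ split into at most $M+1$ consecutive blocks, on each of which $N$ is constant.

Suppose that a block begins with $Y\le B\Lambda$, where $B\ge C_2$. By \eqref{run}, $Y\le12B\Lambda$ on the whole block. By \eqref{jump}, the next block begins with $Y\le25B\Lambda$. The first block begins with $Y\le C_2\Lambda$. Hence $Y(t_p)\le25^{M+1}C_2\Lambda=C_1\Lambda$, a contradiction.

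This proves \eqref{goal}, and with it \eqref{step}.
\end{proof}

\section{Proofs of Theorems \ref{th1}--\ref{th3}}

We restore the index $\ep$.

\medskip
\noindent\textbf{Proof of Theorem \ref{th1}.}
By Lemma \ref{l36},
\begin{equation}\label{Ht}
|\{H_\ep>X\}|\le CX^{-1}\log X\qquad(X\ge2).
\end{equation}
By \eqref{main}, the set in \eqref{t11} lies in $\{H_\ep>e^{\Lambda/K_0}\}$. The set in \eqref{t12} lies in $\{H_\ep>\Lambda\}$. \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{th2}.}
\emph{Step 1: compactness.} Fix $T<\infty$. By \eqref{main} and \eqref{Ht}, $Z_\ep$ is bounded in $L^p(0,T+1)$ for every $p<\infty$, and $\sqrt{D_\ep}$ is bounded in $L^{3/2}(0,T+1)$. Lemma \ref{l31} gives
\[
\|u^\ep_t\|_{H^{-3}}+\|d^\ep_t\|_1\le C(Z_\ep+\sqrt{D_\ep}).
\]
So $(u^\ep,d^\ep)$ is bounded in $C^{1/3}([0,T+1];H^{-3}\times L^1)$.

Let $t\le T$ and $\lm\ge2$. By \eqref{main} and \eqref{Ht}, there is $t'\in[t,t+\lm^{-9}]$ with $Z_\ep(t')\le C\log\lm$. We compare with time $t'$, and use Lemma \ref{l31} and the embedding $W^{1,p}\subset H^{2-2/p}$ for $1<p<2$. This gives
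\[
\|P_\lm u^\ep(t)\|_2+\lm^{2-2/p}\|(P_{2\lm}-P_\lm)d^\ep(t)\|_2\le C_{p,T}\sqrt{\log\lm}.
\]
Hence $(u^\ep,d^\ep)$ is bounded in $L^\infty(0,T;H^{-\delta}\times H^{1-\delta})$ for every $\delta>0$. Now \eqref{conv} follows along a diagonal subsequence, by the Arzel\`a--Ascoli theorem and the inequality $\|f\|_2^2\le\|f\|_{H^{-1}}\|f\|_{H^1}$. Clearly $|d|=1$. Part (a) of Definition \ref{def} follows from \eqref{basic} and Lemma \ref{l31}.

We may assume that $\tau^\ep\rightharpoonup\tau$ in $L^{3/2}(0,T;L^2)$. Then $d_t+u\cdot\na d=\tau$, so $d\in W^{1,1}(\T\times(0,T))$. Since $|d|=1$, we get $d\cdot\tau=0$. Passing to the limit in \eqref{i1} gives $d\times\tau=\div b$. This proves (c).

\emph{Step 2: the energy.} By Helly's theorem we may assume that $E_\ep/(\pi L)$ converges pointwise to a nonincreasing function. By \eqref{t11}, the limit is an integer almost everywhere. This defines the times $T_i$ and the integers $N_i$.

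Let $t\in(T_i,T_{i+1})$, and put $t_-=\frac12(T_i+t)$ and $t_+=t+\frac12\min(1,T_{i+1}-t)$. For small $\ep$ we have $g_\ep=|E_\ep-\pi N_iL|$ on $[t_-,t_+]$.

If $E_\ep(t)-\pi N_iL>K_0\log X$ with $X\ge2$, then $g_\ep>K_0\log X$ on $[t_-,t]$. By \eqref{distr}, this forces $t-t_-\le C/X$. In the same way, $E_\ep(t)-\pi N_iL<-K_0\log X$ forces $t_+-t\le C/X$. This proves \eqref{t22}.

\emph{Step 3: the defects.} By \eqref{Ht} and Fatou's lemma, $\liminf_\ep H_\ep(t)<\infty$ for a.e.\ $t$. Fix such a $t\in(T_i,T_{i+1})$, and take any subsequence along which $H_\ep(t)$ is bounded. Then $t$ is regular for small $\ep$. By \eqref{main} and \eqref{key}, $b^\ep(t)$ is bounded in $H^1$. By Lemma \ref{l32}, $s_\ep(t)$ is bounded away from zero.

Extract further so that the centres of the cores converge and their degrees are fixed. Let $x_\alpha$ be the distinct limit points. For small $\ep$, the centres tending to $x_\alpha$ form a cluster of diameter less than $s_\ep(t)$. By Lemma \ref{l25}(iii), its total degree $n_\alpha$ is nonzero, and $\sum n_\alpha^2=N_\ep(t)$. By \eqref{quant}, $N_\ep(t)=N_i$ for small $\ep$.

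The maps $d^\ep(t)$ are bounded in $W^{1,3/2}$ and converge to $d(t)$ in $L^3$. So \eqref{s2} gives \eqref{dec}. In particular $\curl j(d(t))=2\pi\sum n_\alpha\delta_{x_\alpha}$, and the $x_\alpha$ and $n_\alpha$ do not depend on the subsequence. Since $\sum n_\alpha=0$, the integer $N_i$ is even. This proves (b) and assertion 1).

Every core tends to a defect. So Lemma \ref{l22} gives, along the subsequence just chosen,
\begin{equation}\label{strong}
d^\ep(t)\to d(t)\quad\text{in }H^1_{\rm loc}(\T\setminus\{x_\alpha(t)\}).
\end{equation}

\emph{Step 4: the stress away from the defects.} For smooth divergence-free $v$ put $S_\ep(t)[v]=\int\na d^\ep\odot\na d^\ep:\na v\,dx$. By Lemma \ref{l31}, we may assume that $S_\ep[v]\rightharpoonup\bar S[v]$ for all $v$ and $Z_\ep\rightharpoonup\bar Z$, weakly in $L^2_{\rm loc}[0,\infty)$. Moreover,
\[
|\bar S(t)[v]|\le C\bar Z(t)\|\na v\|_\infty .
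\]
Then \eqref{weak} holds with $\bar S$ in place of $S$. It remains to show that $\bar S=S$.

Fix $v$, and consider the times at which $\supp\na v$ contains no defect. By \eqref{strong}, for each $X$ we have
\[
\mathbf 1_{\{H_\ep\le X\}}\big(S_\ep[v]-S[v]\big)\to0
\]
at almost all such times. By \eqref{Ht}, $S_\ep[v]\to S[v]$ locally in measure on this set of times. So $\bar S[v]=S[v]$ there.

We apply this to a countable $C^1$-dense family of fields with $\na v=0$ on a given finite union of rational discs, and then to all such unions. For a.e.\ $t$ the functional $\bar S(t)-S(t)$ is continuous in the $C^1$ norm, by \eqref{circ}. Hence it vanishes on all fields that are constant near each defect.

A smooth field with $\na v(x_\alpha)=0$ for all $\alpha$ is a $C^1$ limit of such fields. To see this, cut off the cubic Taylor remainder of a local stream function. Consequently there are trace-free matrices $\Xi_\alpha(t)$ such that
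\begin{equation}\label{Xi}
\bar S(t)[v]=S(t)[v]+\sum_\alpha\Xi_\alpha(t):\na v(x_\alpha(t)).
\end{equation}

\emph{Step 5: no stress concentrates at the defects.} Order the defects lexicographically, so that $x_\alpha$, $n_\alpha$ and $\Xi_\alpha$ are measurable in $t$. By Lusin's theorem, almost all of $(T_i,T_{i+1})$ is covered by countably many compact sets $\mathcal K$ with the following properties. On $\mathcal K$ the number of defects and their degrees are constant, $x_\alpha$ and $\Xi_\alpha$ are continuous, and $\|b\|_{H^1}$ is bounded.

By \eqref{t22}, $\|u\|_{H^1}^2+\|\tau\|_2^2$ is locally integrable on $(T_i,T_{i+1})$. Let $t_0\in\mathcal K$ be a Lebesgue point of this function and of $(1+\bar Z)\mathbf 1_{\mathcal K^c}$.

Rescale parabolically about $(x_\alpha(t_0),t_0)$ by a factor $\rho\to0$, as in Lemma \ref{l32}. As in \eqref{resc}, $\tilde u\to0$ in $L^2(0,1;H^1_{\rm loc})$ and $\tilde\tau\to0$ in $L^2(0,1;L^2_{\rm loc})$. So $\tilde d(\vartheta)-\tilde d(0)\to0$ in $H^{-1}_{\rm loc}$, uniformly in $\vartheta\in[0,1]$.

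For $t=t_0+\rho^2\vartheta\in\mathcal K$, formula \eqref{dec} gives, uniformly in $\vartheta$,
\begin{equation}\label{blow}
j(\tilde d(\vartheta))-n_\alpha\Gamma(\cdot-y_\vartheta)\to0\ \text{ in }L^4_{\rm loc},\qquad y_\vartheta\triangleq\frac{x_\alpha(t)-x_\alpha(t_0)}\rho .
\end{equation}
These maps $\tilde d(\vartheta)$ are bounded in $W^{1,3/2}_{\rm loc}$. Hence $j(\tilde d(\vartheta))-j(\tilde d(0))\to0$ in distributions. Since $n_\alpha\ne0$, it follows that $y_\vartheta\to0$ uniformly.

Let $v\in C_c^\infty(\R^2)$ be divergence free, and put $v_\rho(x)=\rho\,v((x-x_\alpha(t_0))/\rho)$. By \eqref{blow} and \eqref{circ}, $S(t)[v_\rho]\to0$ uniformly for these $t$. So \eqref{Xi} gives
\[
\bar S(t)[v_\rho]\to\Xi_\alpha(t_0):\na v(0).
\]
The times outside $\mathcal K$ are negligible, by the choice of $t_0$. Test the momentum equation with $\chi(\vartheta)v_\rho$, where $\chi\in C_c^\infty(0,1)$ has integral $1$. All terms containing $\tilde u$ tend to zero, and we obtain $\Xi_\alpha(t_0):\na v(0)=0$.

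Every trace-free matrix is of the form $\na v(0)$. Hence $\Xi_\alpha(t_0)=0$, which proves (d).

\emph{Step 6: the case $N_k=0$.} Let $t_1>T_k$. By \eqref{t22} and \eqref{law}, $u$ and $j=b$ lie in $L^\infty(t_1,\infty;L^2)$, and their gradients lie in $L^2(t_1,\infty;L^2)$. Thus $u,j\in L^4_{\rm loc}$ and $d\in H^1_{\rm loc}$ in space-time.

A circle-valued $H^1$ map on a simply connected domain has an $H^1$ lifting \cite{BZ}. So, as in \cite{LW1}, $d=e^{i(\mathbf k\cdot x+\phi)}$ for $t>T_k$, with $\phi$ periodic and with a constant $\mathbf k\in2\pi\mathbb Z^2$. By (c),
\[
\phi_t+u\cdot(\mathbf k+\na\phi)=\Delta\phi .
\]
Consequently $(u,j^\bot)$ is a finite-energy weak solution of the two-dimensional viscous and resistive MHD equations. Such solutions are smooth for positive times \cite{ST}, so $(u,d)$ is smooth for $t>T_k$. With $m_0=\int u\,dx$, the energy identity reads
\[
\frac12\frac d{dt}\big(\|u-m_0\|_2^2+\|\na\phi\|_2^2\big)+\mu\|\na u\|_2^2+\|\Delta\phi\|_2^2=0 .
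\]
Poincar\'e's inequality gives the exponential decay. \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{th3}.}
The map $d\mapsto j(d)$ is continuous from $H^{1/2}$ into distributions. By \eqref{conv}, $\curl j(d(t))$ is therefore continuous in $t\in[0,\infty)$. It is nonzero at $t=0$, so $N_0\ne0$. By \eqref{dip} and \eqref{law}, $N_0\le2$. Since $N_0$ is even, $N_0=2$.

For $0<t<T_1$, the lower bound in \eqref{t22} and $E_\ep(t)\le E_\ep(0)$ give
\[
-C\log\Big(2+\frac1{T_1-t}\Big)\le2\pi\log l+M .
\]
Letting $t\to0$, we find
\[
2+\frac1{T_1}\ge e^{-M/C}\,l^{-2\pi/C}.
\]
If $l_0$ is small, it follows that $T_1$ is finite and $T_1\le Cl^{\,c}$. Then $N_1=0$ and $k=1$, and assertion 3) of Theorem \ref{th2} applies.

For a.e.\ $t<T_1$ there are exactly two defects $x_\pm(t)$, of degrees $\pm1$. Since $\curl j(d(t))$ is continuous and vanishes for $t>T_1$, we have $\delta_{x_+(t)}-\delta_{x_-(t)}\to0$ in distributions as $t\uparrow T_1$. Hence $|x_+(t)-x_-(t)|\to0$. \qed

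\begin{thebibliography}{99}\small

\bibitem{BBH} F. Bethuel, H. Brezis, F. H\'elein, \emph{Ginzburg--Landau Vortices}, Birkh\"auser, Boston, 1994.

\bibitem{BOS1} F. Bethuel, G. Orlandi, D. Smets, Collisions and phase-vortex interactions in dissipative Ginzburg--Landau dynamics, \emph{Duke Math. J.} 130 (2005).

\bibitem{BOS2} F. Bethuel, G. Orlandi, D. Smets, Quantization and motion law for Ginzburg--Landau vortices, \emph{Arch. Ration. Mech. Anal.} 183 (2007).

\bibitem{BOS3} F. Bethuel, G. Orlandi, D. Smets, Dynamics of multiple degree Ginzburg--Landau vortices, \emph{Comm. Math. Phys.} 272 (2007).

\bibitem{BZ} F. Bethuel, X. Zheng, Density of smooth functions between two manifolds in Sobolev spaces, \emph{J. Funct. Anal.} 80 (1988).

\bibitem{De} J.-M. Delort, Existence de nappes de tourbillon en dimension deux, \emph{J. Amer. Math. Soc.} 4 (1991).

\bibitem{DHW} H. Du, T. Huang, C. Wang, Weak compactness property of simplified nematic liquid crystal flows in dimension two, \emph{Math. Z.} 302 (2022).

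\bibitem{Er} J. L. Ericksen, Conservation laws for liquid crystals, \emph{Trans. Soc. Rheol.} 5 (1961).

\bibitem{FHM} Z. Feng, M.-C. Hong, Y. Mei, Convergence of the Ginzburg--Landau approximation for the Ericksen--Leslie system, arXiv:1804.08203.

\bibitem{GHL} Z. Gan, X. Hu, F. Lin, Defects in liquid crystal flows, \emph{SIAM J. Math. Anal.} 54 (2022).

\bibitem{Hong} M.-C. Hong, Global existence of solutions of the simplified Ericksen--Leslie system in dimension two, \emph{Calc. Var. Partial Differential Equations} 40 (2011).

\bibitem{HX} M.-C. Hong, Z. Xin, Global existence of solutions of the liquid crystal flow for the Oseen--Frank model in $\R^2$, \emph{Adv. Math.} 231 (2012).

\bibitem{JS} R. L. Jerrard, H. M. Soner, Dynamics of Ginzburg--Landau vortices, \emph{Arch. Ration. Mech. Anal.} 142 (1998).

\bibitem{KLM} E. I. Kats, V. V. Lebedev, S. V. Malinin, Disclination motion in hexatic and smectic-C films, arXiv:cond-mat/0205247.

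\bibitem{Kor} J. Kortum, Concentration-cancellation in the Ericksen--Leslie model, \emph{Calc. Var. Partial Differential Equations} 59 (2020).

\bibitem{LW1} Q. Lei, L. Wang, Global existence and large-time behavior of strong solutions to the two-dimensional compressible nematic liquid crystal flows with large initial data and vacuum, arXiv:2609.23764.

\bibitem{LW2} Q. Lei, L. Wang, Global existence and large-time asymptotic behavior of strong solutions to the two-dimensional nematic liquid crystal flows with large initial data and vacuum, arXiv:2609.23760.

\bibitem{Le} F. M. Leslie, Some constitutive equations for liquid crystals, \emph{Arch. Ration. Mech. Anal.} 28 (1968).

\bibitem{Lin89} F. Lin, Nonlinear theory of defects in nematic liquid crystals; phase transition and flow phenomena, \emph{Comm. Pure Appl. Math.} 42 (1989).

\bibitem{Lin96} F. Lin, Some dynamical properties of Ginzburg--Landau vortices, \emph{Comm. Pure Appl. Math.} 49 (1996).

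\bibitem{LLW} F. Lin, J. Lin, C. Wang, Liquid crystal flows in two dimensions, \emph{Arch. Ration. Mech. Anal.} 197 (2010).

\bibitem{LL} F. Lin, C. Liu, Nonparabolic dissipative systems modeling the flow of liquid crystals, \emph{Comm. Pure Appl. Math.} 48 (1995).

\bibitem{LWa} C. Liu, N. J. Walkington, Approximation of liquid crystal flows, \emph{SIAM J. Numer. Anal.} 37 (2000).

\bibitem{Scho} S. Schochet, The weak vorticity formulation of the 2-D Euler equations and concentration-cancellation, \emph{Comm. Partial Differential Equations} 20 (1995).

\bibitem{Sch} M. E. Schonbek, $L^2$ decay for weak solutions of the Navier--Stokes equations, \emph{Arch. Ration. Mech. Anal.} 88 (1985).

\bibitem{Se} S. Serfaty, Vortex collisions and energy-dissipation rates in the Ginzburg--Landau heat flow, Parts I and II, \emph{J. Eur. Math. Soc.} 9 (2007).

\bibitem{ST} M. Sermange, R. Temam, Some mathematical questions related to the MHD equations, \emph{Comm. Pure Appl. Math.} 36 (1983).

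\bibitem{Str} M. Struwe, On the asymptotic behavior of minimizers of the Ginzburg--Landau model in 2 dimensions, \emph{Differential Integral Equations} 7 (1994).

\bibitem{TDY} G. T\'oth, C. Denniston, J. M. Yeomans, Hydrodynamics of topological defects in nematic liquid crystals, arXiv:cond-mat/0201378.

\end{thebibliography}

\end{document}
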